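\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\proofend}{\hfill $\Box$}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\step}[1]{\medskip\noindent\underline{Step #1:}}

\title{Localized resonance and anomalous dissipation\\ for generic plasmonic bodies in three dimensions}
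\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the behaviour, as $\delta\to0$, of the field around a body of permittivity $-1+i\delta$ in $\mR^3$, for an open and dense set of smooth shapes. For every source the dissipated power has a finite limit, and the field converges away from finitely many curves on the boundary. Unless every component of the boundary is convex, the limiting power is positive for most sources. The heat is then produced on the closed asymptotic curves of the boundary and at finitely many parabolic points. For a larger class of bodies, which contains the round tori, the limit of the power decides the type of resonance: it is zero when there is no resonance, positive and finite when the resonance is localized, and infinite when the resonance is complete. A main step is to prove that the asymptotic curves of a $C^\infty$ generic closed surface form a Morse--Smale system.
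\end{abstract}

\section{Introduction and statement of the main results}

The theory of materials with negative parameters goes back to Veselago \cite{Ve}. Its most singular case is an interface between the permittivities $1$ and $-1+i\delta$, where the loss $\delta$ is small. Nicorovici, McPhedran, and Milton \cite{NMM} found that the field around a circular shell of this kind can blow up in one region and converge in another as $\delta\to0$. This is called localized resonance. Milton and Nicorovici \cite{MN} related it to cloaking, and in the subsequent mathematical work \cite{ACKLM,KLSW} resonance is detected through the power dissipated into heat.

H.-M. Nguyen and L. H. Nguyen \cite{NN} asked how the power and the localization of the resonance are connected in general. They solved two radial problems. In the first, the resonance is localized although the power is bounded. In the second, the power blows up and the resonance is complete, meaning that the field blows up at the same rate in every open set. They concluded that any connection has to involve the geometry. H.-M. Nguyen \cite{Ng15} then established one for the special class of doubly complementary media.

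For a smooth homogeneous isotropic body in $\mR^3$, the limit $\delta\to0$ is understood when the interfaces have positive curvature. The lossless problem is then Fredholm in suitable spaces and there is no anomalous resonance; see Ola \cite{Ola}, Kettunen, Lassas, and Ola \cite{KLO}, and \cite{Ng16,CPP,AKMN}. Little is known beyond this case. A flat piece of the boundary makes the field unbounded for some sources \cite{KLO}, and the computations of Ando, Kang, Miyanishi, and Nakazawa \cite{AKMN} indicate that a torus behaves quite differently from a convex body. In this paper we describe the limit, and answer the question of \cite{NN}, for generic smooth bodies of any topology.

\medskip
Let $\Omega\subset\mR^3$ be a bounded open set with smooth boundary $\Gamma$. We allow $\Gamma$ to be disconnected, so that core-shell structures are included. For $0\le\delta\le1$ set
\[
\eps_\delta=-1+i\delta\ \mbox{ in }\Omega,\qquad \eps_\delta=1\ \mbox{ in }\mR^3\setminus\Omega .
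\]
A \emph{source} is a function $f\in L^2(\mR^3)$ with compact support in $\mR^3\setminus\overline\Omega$. For $\delta>0$ let $u_\delta\in H^1_{loc}(\mR^3)$ be the unique solution, tending to $0$ at infinity, of
\begin{equation}\label{eq-main}
\dive(\eps_\delta\nabla u_\delta)=f\quad\mbox{in }\mR^3 .
\end{equation}
The power is
\[
E_\delta(f)=\delta\int_\Omega|\nabla u_\delta|^2\,dx .
\]
We write $\cH\psi$ for the harmonic extension of $\psi$ from $\Gamma$ to $\mR^3\setminus\Gamma$ that vanishes at infinity. The space of lossless modes is
\[
\cN=\{\psi\in C^\infty(\Gamma):\ \dive(\eps_0\nabla\cH\psi)=0\mbox{ in }\mR^3\}.
\]

The first result connects the power with the type of resonance.

\begin{theorem}\label{thm1}
Assume that $\Gamma$ is nontrapping (see Definition~\ref{def1}). Then $\dim\cN<\infty$, and there is a compact set $S\subset\Gamma$ of zero area with the following property. For every source $f$ the limit $E(f)=\lim_{\delta\to0}E_\delta(f)\in[0,+\infty]$ exists, and:
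\begin{enumerate}
\item Case 1: $E(f)=0$. There is no resonance: $\nabla u_\delta$ converges in $L^2(\mR^3)$.
\item Case 2: $0<E(f)<+\infty$. The resonance is localized: the energy in $\Omega$ grows like $E(f)/\delta$, but $u_\delta$ converges in $H^1_{loc}(\mR^3\setminus S)$.
\item Case 3: $E(f)=+\infty$. The resonance is complete: $\delta^2\int_O|\nabla u_\delta|^2$ has a finite positive limit for every nonempty open set $O\subset\mR^3$.
\end{enumerate}
Case 3 occurs if and only if $\int f\,\cH\psi\ne0$ for some $\psi\in\cN$. If every component of $\Gamma$ is a convex surface, Case 2 does not occur. Otherwise, for every ball $O\subset\subset\mR^3\setminus\overline\Omega$, the sources in $L^2(O)$ that fall into Case 1 form a closed subspace of infinite codimension.
\end{theorem}

The hypothesis concerns the asymptotic curves of $\Gamma$. Let $II$ be the second fundamental form, with the sign that makes it negative when $\Omega$ is a ball. On $T^*\Gamma\setminus0$ put
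\begin{equation}\label{def-p}
r=|\xi|,\qquad p(x,\xi)=II_x(\tau,\tau),\qquad q=rp,
\end{equation}
where $\tau$ is a unit tangent vector with $\xi(\tau)=0$. The Hamiltonian vector field $H_q$ commutes with dilations in $\xi$. It therefore induces a vector field $X$ on the cosphere bundle $S^*\Gamma$, whose flow preserves
\[
\Sigma=\{p=0\}\subset S^*\Gamma .
\]
The projection $\pi:S^*\Gamma\to\Gamma$ maps the orbits in $\Sigma$ to the asymptotic curves of $\Gamma$, continued through their cusps on the parabolic set. By a \emph{closed asymptotic curve} we mean the projection of a closed orbit. The zeros of $X$ in $\Sigma$ project to special parabolic points, called \emph{godrons}. The antipodal map $\xi\mapsto-\xi$ preserves $\Sigma$ and reverses $X$.

\begin{definition}\label{def1}
An {\bf escape function} is a real $k\in C^\infty(T^*\Gamma\setminus0)$, positively homogeneous of degree $1$, such that $H_qk>0$ on $\{q=0\}$. We say that $\Gamma$ is {\bf nontrapping} if it has an escape function.
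\end{definition}

\begin{remark}
Surfaces of positive curvature are nontrapping, because $\Sigma$ is empty. So are round tori, for which $S$ lies in two circles (Section~\ref{sect-torus}). Case 3 does occur: $\cN\neq\{0\}$ for the oblate spheroid whose axial depolarization factor is $1/2$; see, e.g., \cite{GHS}.
\end{remark}

\begin{remark}
In Case 3 the normalized field $u_\delta/\sqrt{E_\delta}$ blows up in every open set. Hence cloaking by anomalous localized resonance, in the sense of \cite{ACKLM}, never takes place for a nontrapping body.
\end{remark}

The second result locates the heat.

\begin{theorem}\label{thm2}
Assume that $\Gamma$ is Morse--Smale (see Definition~\ref{def2}). Let $\cA$ be the union of its closed asymptotic curves and of its godrons that are not saddles. Then $\Gamma$ is nontrapping, and one can take for $S$ the union of $\cA$, the saddle godrons, and finitely many asymptotic curves issuing from them. Moreover:
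\begin{enumerate}
\item There is $\kappa>0$ such that, if $E(f)<+\infty$ and $U$ is a neighbourhood of $\cA$ in $\mR^3$, then
\begin{equation}\label{heat1}
\delta\int_{\Omega\setminus U}|\nabla u_\delta|^2\,dx=O(\delta^\kappa).
\end{equation}
\item Let $\mathcal C$ be one of the curves or points that make up $\cA$, and let $O\subset\subset\mR^3\setminus\overline\Omega$ be a ball. For every $f\in L^2(O)$ outside a closed subspace of infinite codimension there is $c>0$ such that
\begin{equation}\label{heat2}
\liminf_{\delta\to0}\ \delta\int_{\Omega\cap U}|\nabla u_\delta|^2\,dx\ge c\quad\mbox{for every neighbourhood $U$ of }\mathcal C .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{definition}\label{def2}
We say that $\Gamma$ is {\bf Morse--Smale} if $dp\ne0$ on $\Sigma$ and $X$ is a Morse--Smale field on $\Sigma$. This means that $X$ has finitely many zeros and closed orbits, all hyperbolic, that every orbit tends to one of them in each time direction, and that no orbit runs from a saddle to a saddle.
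\end{definition}

The third result says that this is the typical situation.

\begin{theorem}\label{thm3}
The bodies for which $\Gamma$ is Morse--Smale and $\cN=\{0\}$ form an open and dense set in the $C^\infty$ topology.
\end{theorem}

Together the three theorems give the following statement.

\begin{corollary}
For an open and dense set of smooth bodies in $\mR^3$ and for every source, the power has a finite limit and $u_\delta$ converges away from finitely many curves and points of $\Gamma$. Resonance occurs exactly when the limiting power is positive, and it is always localized. Resonant sources exist if and only if some component of $\Gamma$ is not convex.
\end{corollary}

We make no claim about surfaces that have no escape function, such as those with a flat piece.

\medskip
The mechanism is as follows. The source excites surface waves that travel along asymptotic curves. Their frequency grows without bound as they approach $\cA$, so that any loss, however small, absorbs them. Colin de Verdi\`ere and Saint-Raymond \cite{CSR} identified such a mechanism for operators of order zero that model internal waves in fluids. We take the notion of escape function from Colin de Verdi\`ere \cite{CdV}. The estimates of Section~\ref{sect-thm1} are radial estimates in the sense of Melrose \cite{Me} and Vasy \cite{Va}, applied as in Dyatlov and Zworski \cite{DZ}. Estimates of this kind with a viscous term appear in \cite{DZ15,GZ,FW}.

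The absence of heat at the saddles comes from the uncertainty principle; related ideas are used in scattering theory \cite{HMV,HS}. The proof of Theorem~\ref{thm3} follows the outline of Peixoto's density theorem \cite{Pe,PdM}. That theorem cannot be applied directly, because only $\Gamma$ may be perturbed, and every perturbation of $\Gamma$ moves both families of asymptotic curves. The new tool is Lemma~\ref{lem-twist}, which moves all of them to the same side. Garcia, Gutierrez, and Sotomayor \cite{GGS} studied the structural stability of asymptotic curves. We know of no earlier $C^\infty$ density theorem for them.

\medskip
Theorems~\ref{thm1}, \ref{thm2}, and \ref{thm3} are proved in Sections~\ref{sect-thm1}, \ref{sect-thm2}, and \ref{sect-thm3}. Section~\ref{sect-torus} treats tori of revolution.

\section{Proof of Theorem~\ref{thm1}}\label{sect-thm1}

\subsection{Preliminaries}

We first reduce \eqref{eq-main} to $\Gamma$. Let $\nu$ be the outward normal of $\Omega$, and set
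\[
\Lambda_i\psi=\partial_\nu\cH\psi\big|_{\rm int},\qquad \Lambda_e\psi=-\partial_\nu\cH\psi\big|_{\rm ext},\qquad P=\Lambda_i-\Lambda_e .
\]
Both $\Lambda_i$ and $\Lambda_e$ are symmetric classical pseudodifferential operators. They differ from $\sqrt{-\Delta_\Gamma}$ by operators of order $0$ with principal symbols $p/2$ and $-p/2$ respectively \cite[Chapter 12, Appendix C]{Ta}. Thus $P$ has order $0$ and principal symbol $p$, and $\cN=\ker P\cap C^\infty$.

Let $v_f$ vanish in $\overline\Omega$ and at infinity, and solve $\Delta v_f=f$ outside $\overline\Omega$. The function $g_f=-\partial_\nu v_f|_{\rm ext}$ is smooth, and Green's formula gives
\begin{equation}\label{green}
\la g_f,\psi\ra=\int f\,\overline{\cH\psi}\,dx\quad\mbox{for }\psi\in\mathcal D'(\Gamma).
\end{equation}
By the transmission conditions, $u_\delta=v_f+\cH\phi_\delta$ with $(P-i\delta\Lambda_i)\phi_\delta=g_f$. Put $D=(1-\Delta_\Gamma)^{1/2}$ and
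\[
Q=D^{1/2}PD^{1/2},\quad L=D^{1/2}\Lambda_iD^{1/2},\quad Q_\delta=Q-i\delta L,\quad F_f=D^{1/2}g_f .
\]
The principal symbols of $Q$ and $L$ are $q$ and $r^2$. For $\delta>0$ the operator $Q_\delta$ is elliptic and invertible. With $w_\delta=D^{-1/2}\phi_\delta$ the problem becomes
\begin{equation}\label{reduced}
Q_\delta w_\delta=F_f,\qquad E_\delta(f)=\delta\la Lw_\delta,w_\delta\ra=-\im\la F_f,w_\delta\ra .
\end{equation}

\begin{lemma}\label{lem-uc}
If $\psi\in\mathcal D'(\Gamma)$, $P\psi=0$, and $\cH\psi$ is constant on a nonempty open set, then $\psi=0$.
\end{lemma}

\noindent{\bf Proof.} The function $\cH\psi$ is constant on a component of $\mR^3\setminus\Gamma$. On the boundary of this component $\psi$ is constant and $\Lambda_i\psi=\Lambda_e\psi=0$. By uniqueness for the Cauchy problem, $\cH\psi$ takes the same value on the adjacent components. So it is constant everywhere, and it vanishes at infinity. \proofend

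\medskip
Fix an escape function $k$. Its existence implies that $dq\ne0$ on $\{q=0\}$, so $\Sigma$ is a closed surface. We identify conic subsets of $T^*\Gamma\setminus0$ with subsets of $S^*\Gamma$. Define
\begin{equation}\label{def-K}
K=\{z\in\Sigma:\ k\ge0\mbox{ on the whole orbit of }z\},\qquad S=\pi(K).
\end{equation}

\begin{lemma}\label{lem-K}
The set $K$ is compact, it has zero area in $\Sigma$, and $k>0$ on $K$. Every point of $\Sigma\setminus K$ lies in $\{k'<0\}$ for some escape function $k'$. If $\Sigma\ne\emptyset$, then $K\ne\emptyset$.
\end{lemma}

\noindent{\bf Proof.} Compactness is clear. On $\{q=0\}$ we have $H_qk\ge cr\ge c'|k|$. Hence an orbit meets $\{k=0\}$ at most once, and $k$ changes sign there. This gives $k>0$ on $K$. In the cone over $K$, the flow for a large negative time maps $\{k\le1\}$ into $\{k\le1/2\}$. The Liouville measure of $\{q=0\}$ is invariant and homogeneous of degree $1$, so these sets have measure zero.

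For the second assertion take $k'=k\circ\exp(tH_q)$ with a suitable $t$. Finally, the first assertion applied to $(-q,-k)$ shows that $k>0$ at some point of $\Sigma$ if $\Sigma\neq\emptyset$. The $\omega$-limit set of that point lies in $K$. \proofend

\medskip
We use the standard calculus and the sharp G\r{a}rding inequality \cite[Section 18.1]{Ho}. Let $\Psi^s$ denote the operators of order $s$. Fix a linear quantization $\Op$ that maps real symbols to symmetric operators, maps $1$ to the identity, and does not enlarge microsupports. Homogeneous symbols are cut off near $\xi=0$. Write
\[
\|w\|_s=\|D^sw\|_{L^2},\qquad\|w\|=\|w\|_0,\qquad \|w\|_{s,\delta}^2=\|w\|_s^2+\delta\|w\|_{s+1}^2 .
\]
Let $(w_\delta)$ be bounded in some Sobolev space. We call it \emph{$s$-regular} on an open set $U\subset S^*\Gamma$ if $\|Aw_\delta\|_{s,\delta}$ is bounded for each $A\in\Psi^0$ microsupported in $U$. We call it \emph{$\infty$-regular} on $U$ if this holds for all $s$. Constants $c,C>0$ never depend on $\delta$.

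\begin{lemma}\label{lem-comm}
Let $T\in\Psi^1$ be classical with real principal symbol $t$, let $\gamma$ be the principal symbol of $\frac i2(T-T^*)\in\Psi^0$, and put $T_\delta=T-i\delta L$. Let $b$ and $e$ be real, homogeneous of degrees $s$ and $2s-1$, and supported in an open set $U$. Put $B=\Op(b)$ and $Z=\Op(e)$. If $w$ is microlocally smooth on $U$, then
\begin{equation}\label{identity}
-\im\la BT_\delta w,Bw\ra+\re\la T_\delta w,Zw\ra=\re\la(G+\delta G')w,w\ra+\delta\|Bw\|_1^2 .
\end{equation}
Here $G\in\Psi^{2s}$ and $G'\in\Psi^{2s+1}$ are microsupported in $U$, and the principal symbol of $G$ is $\gamma b^2-bH_tb+et$.

Suppose moreover that each $w_\delta$ is microlocally smooth on $U$, and that $(w_\delta)$ is $(s-\frac12)$-regular on $U$ and $s$-regular on an open set $U'$. If $\gamma b^2-bH_tb+et\ge cb^2$ outside a compact subset of $U'$, then
\begin{equation}\label{basic}
c\|Bw_\delta\|^2+\delta\|Bw_\delta\|_1^2\le|\la BT_\delta w_\delta,Bw_\delta\ra|+|\la T_\delta w_\delta,Zw_\delta\ra|+C .
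\end{equation}
\end{lemma}

\noindent{\bf Proof.} For symmetric $T_0$ and $A$ one has $\im\la T_0w,Aw\ra=\frac12\la i[T_0,A]w,w\ra$. Apply this with $T_0=\frac12(T+T^*)$ and $A=B^2$. Since $BL-D^2B\in\Psi^{s+1}$ and $ZL\in\Psi^{2s+1}$, we get \eqref{identity}.

Next choose $B'\in\Psi^s$, microsupported in $U\cap U'$, such that $G-cB^2+B'^*B'$ has a nonnegative principal symbol. Apply the sharp G\r{a}rding inequality to this operator. Its remainder and the term $\delta\la G'w_\delta,w_\delta\ra$ are bounded by $(s-\frac12)$-regularity, and $\|B'w_\delta\|$ is bounded by $s$-regularity on $U'$. \proofend

\medskip
The last lemma deals with the flux of energy towards infinite frequency. A \emph{barrier} is a real $\ell\in C^\infty(S^*\Gamma)$ such that
\[
k>0\ \mbox{ on }\Sigma\cap\{\ell\ge0\},\qquad X\ell>0\ \mbox{ on }\Sigma\cap\{0\le\ell\le1\}.
\]
Below, $\chi$ is any smooth nondecreasing function equal to $0$ near $(-\infty,0]$ and to $1$ near $[1,\infty)$. Suppose that $w\in H^{-\sigma}$ for all $\sigma>0$, that $Qw\in H^1$, and that $w$ is microlocally in $L^2$ on $\{0<\ell<1\}$. Define
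\begin{equation}\label{def-flux}
\Phi_\ell(w)=\tfrac12\la i[Q,A]w,w\ra-\im\la Qw,Aw\ra,\qquad A=\Op(\chi(\ell)^2).
\end{equation}
This makes sense because $[Q,A]\in\Psi^0$ is microsupported in $\{0<\ell<1\}$.

\begin{lemma}\label{lem-flux}
The number $\Phi_\ell(w)$ does not depend on $\chi$. If $\Phi_\ell(w)=0$ and $Qw$ is microlocally smooth on $\{\ell>0\}$, then so is $w$.
\end{lemma}

\noindent{\bf Proof.} The expression in \eqref{def-flux} vanishes when $A$ is symmetric and smoothing. By cutting off symbols at high frequency and passing to the limit, we see that it also vanishes for $A=\Op(a)$, with $a$ real, in two cases: $a$ has negative order, or $a$ has order $0$ and is supported in $\{0<\ell<1\}$. The second case gives the independence of $\chi$.

Now let $\Phi_\ell(w)=0$ and $s>0$, and assume that $w\in H^{s-1/2}$ microlocally on $\{\ell>0\}$. This is true for $s=1/4$. Choose $\rho>0$, homogeneous of degree $1$ and equal to $k$ near $\Sigma\cap\{\ell\ge0\}$. For $0<\tau\le1$ put
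\[
a_\tau=\frac{\chi(\ell)^2\rho^{2s}}{1+\tau\rho^{2s}}=\frac1\tau\Big(\chi(\ell)^2-\frac{\chi(\ell)^2}{1+\tau\rho^{2s}}\Big),\qquad b_\tau=\frac{\chi(\ell)\rho^{s}}{1+\tau\rho^{2s}} .
\]
By the second formula for $a_\tau$, the expression in \eqref{def-flux} vanishes for $A=\Op(a_\tau)$. The symbols $a_\tau$ and $b_\tau$ are bounded in $S^{2s}$ and $S^s$, so $\la Qw,\Op(a_\tau)w\ra$ is bounded. In a fixed neighbourhood of $\Sigma$ we have $H_qa_\tau\ge cb_\tau^2$, uniformly in $\tau$. On $\{\ell>0\}\setminus\Sigma$, $w$ is smooth by ellipticity. The sharp G\r{a}rding inequality now bounds $\|\Op(b_\tau)w\|$ uniformly in $\tau$. Letting $\tau\to0$ and varying $\chi$, we get $w\in H^s$ on $\{\ell>0\}$. Induction completes the proof. \proofend

\medskip
Put $h=k/r$. Since $Xh=(H_qk-hH_qr)/r$, we have $Xh>0$ on $\Sigma\cap\{|h|\le2\eta\}$ for small $\eta>0$. Thus $\ell_0=h/\eta-1$ is a barrier, and $K\subset\{\ell_0>1\}$ if $\eta$ is small. Call $w$ \emph{outgoing} if $w\in H^{-\sigma}$ for all $\sigma>0$, $Qw\in C^\infty$, and $\WF(w)\subset K$. For such $w$ and $\ell=\ell_0$, one may replace $A$ by the identity in \eqref{def-flux}. Therefore
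\begin{equation}\label{outgoing}
\Phi_{\ell_0}(w)=-\im\la Qw,w\ra,\quad\mbox{and this number vanishes if and only if }w\in C^\infty .
\end{equation}

\subsection{Proof of Theorem~\ref{thm1}}

There are five steps.

\step{1} We prove that for $0<\sigma<1/4$, $0\le\delta\le1$, and $w\in H^3$,
\begin{equation}\label{global}
\|w\|_{-\sigma}^2+\delta\|w\|_1^2\le C_\sigma\big(\|Q_\delta w\|_1^2+\|w\|_{-1}^2\big).
\end{equation}

We may take $w$ smooth. The bound on $\delta\|w\|_1^2$ follows from $\delta\la Lw,w\ra=-\im\la Q_\delta w,w\ra$. For $s>0$ and small $\eta>0$, both factors of
\begin{equation}\label{source}
b=\chi(-h/\eta-1)\,|k|^s
\end{equation}
decrease along $H_q$ near $\Sigma$, and $-bH_qb\ge cb^2$ there. Make this construction for the escape function $k-3\eta_0r$, with $\eta\le\eta_0$ and $\eta_0$ small. We obtain a symbol $b_1$ that is positive on $\{h\le\eta_0\}$. If $e=Mr^{2s-2}q$ with $M$ large, then $-b_1H_qb_1+eq\ge cb_1^2$ everywhere. By \eqref{identity} and the sharp G\r{a}rding inequality,
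\begin{equation}\label{source-est}
\|\Op(b_1)w\|^2\le C\|Q_\delta w\|_1\|w\|_{2s-1}+C\|w\|_{s-1/2,\delta}^2 .
\end{equation}

Take $s=\sigma$. Let $b_2>0$ be homogeneous of degree $-\sigma$ and equal to $k^{-\sigma}$ on $\{h\ge\eta_0/2\}$. Then $-b_2H_qb_2>0$ on $\Sigma\cap\{b_1=0\}$. Hence, for large $M$,
\[
-b_2H_qb_2+Mr^{-2\sigma-2}q^2+Mr^{-4\sigma}b_1^2\ge cr^{-2\sigma}.
\]
A second use of \eqref{identity} bounds $\|w\|_{-\sigma}^2$ by a multiple of the right side of \eqref{source-est}. Both $2\sigma-1$ and $\sigma-1/2$ are smaller than $-\sigma$, so \eqref{global} follows by interpolation.

We also apply \eqref{source-est} with $\delta=0$ to $(Q,k)$ and to $(-Q,-k)$. The two symbols $b_1$ have no common zero. Hence
\begin{equation}\label{kernel-est}
\|w\|_s\le C_s\|w\|_{s-1/2}\quad\mbox{for }s>0\mbox{ and }w\in N:=\ker Q\cap C^\infty=D^{-1/2}\cN .
\end{equation}
In particular $\dim\cN<\infty$.

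\step{2} Let $F\in H^1$ be microlocally smooth on $\{k<0\}$. Suppose that $Q_\delta w_\delta=c_\delta F$ with bounded numbers $c_\delta$, and that $(w_\delta)$ is bounded in $H^{-1}$. We prove that $(w_\delta)$ is $\infty$-regular on $\{k<0\}$, and on $S^*\Gamma\setminus K$ if $F$ is smooth.

By \eqref{global} the family is $(-\frac14)$-regular everywhere. Each $w_\delta$ is microlocally smooth outside $\WF(F)$. We apply \eqref{basic} with $T=Q$ and $s=\frac14,\frac34,\dots$ in turn. Its right side is bounded whenever $b$ and $e$ are supported away from $\WF(F)$.

First let $U$ be the complement of $\Sigma\cup\WF(F)$. Given $b$, take $e=M\zeta^2r^{2s}/q$, where $\zeta$ has degree $0$, is supported in $U$, and equals $1$ on $\supp b$. For large $M$ the hypothesis of \eqref{basic} holds with $U'=\emptyset$. This gives $\infty$-regularity on $U$. Next let $U=\{k<0\}$, $U'=U\setminus\Sigma$, and $e=0$, and take $b$ from \eqref{source}. Since $\eta$ is arbitrarily small, we get $\infty$-regularity on $\{k<0\}$. If $F$ is smooth, this applies to every escape function, and Lemma~\ref{lem-K} gives the last claim.

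\step{3} We prove the limiting absorption principle.

By Lemma~\ref{lem-uc}, the form $\la L\,\cdot,\cdot\ra$ is positive definite on $N$. So every $F$ can be written uniquely as $F=F'+Ln$ with $n\in N$ and $F'\perp N$. Then
\begin{equation}\label{split}
Q_\delta^{-1}F=\frac i\delta\,n+R_\delta F,\qquad\mbox{where }R_\delta F=Q_\delta^{-1}F' .
\end{equation}
Pairing the equation for $R_\delta F$ with $N$ shows that $R_\delta F\perp LN$.

An outgoing $w$ with $Qw=0$ and $w\perp LN$ vanishes. Indeed it is smooth by \eqref{outgoing}, so $w\in N$ and $\la Lw,w\ra=0$.

Let $F$ be smooth, and suppose that $\|R_\delta F\|_{-1}\to\infty$ along a sequence $\delta\to0$. By \eqref{global} and Step 2, a subsequence of $R_\delta F/\|R_\delta F\|_{-1}$ converges in $H^{-1}$ to an outgoing $w\ne0$ with $Qw=0$ and $w\perp LN$. This is impossible. Thus $(R_\delta F)$ is bounded in $H^{-1}$, and the same compactness and uniqueness show that
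\begin{equation}\label{lap}
R_\delta F\to RF\quad\mbox{in every }H^{-\sigma},\mbox{ and microlocally in $C^\infty$ outside }K .
\end{equation}
Here $RF$ is the unique outgoing solution of $Qw=F'$ with $w\perp LN$. By \eqref{global} and interpolation, we also have
\begin{equation}\label{crude}
\|R_\delta F\|_1=O(\delta^{-1/2}),\qquad \delta\|R_\delta F\|_0\|R_\delta F\|_1=O(\delta^{1/4}).
\end{equation}

\step{4} We establish the three cases.

Take $F=F_f$. By \eqref{reduced} and \eqref{split},
\[
E_\delta(f)=\delta^{-1}\la Ln,n\ra-\im\la F',R_\delta F\ra .
\]
By \eqref{green}, $n\ne0$ if and only if $\int f\,\cH\psi\ne0$ for some $\psi\in\cN$. In that case $E(f)=+\infty$, and \eqref{crude} shows that $\delta\nabla u_\delta\to i\nabla\cH D^{1/2}n$ in $L^2(\mR^3)$. By Lemma~\ref{lem-uc} this limit vanishes on no open set. This is Case 3.

Let $n=0$ and $w=RF$. Then $E_\delta(f)\to\Phi_{\ell_0}(w)<+\infty$. By \eqref{lap}, $\phi_\delta$ converges in $\mathcal D'(\Gamma)$ and in $C^\infty(\Gamma\setminus S)$. Local regularity for the Dirichlet problem shows that $\cH\phi_\delta$ converges in $C^\infty$, up to $\Gamma$ from either side, away from $S$. The set $S$ has zero area by Lemma~\ref{lem-K}. This proves the assertions of Case 2.

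If $E(f)=0$, then $w$ is smooth by \eqref{outgoing}. We have $Q_\delta(w_\delta-w)=i\delta Lw$ and $Lw\perp N$. Therefore $w_\delta-w=i\delta R_\delta(Lw)$, which tends to $0$ in $H^1$ by \eqref{crude}. This is Case 1.

If all components of $\Gamma$ are convex, then $p$ does not change sign on any of them. As $dp\neq0$ on $\Sigma$, it follows that $\Sigma=\emptyset$. Then $RF$ is smooth and Case 2 does not occur. Conversely, if $\Sigma=\emptyset$, the curvature is positive and all components are convex by Hadamard's theorem. The last assertion of the theorem will thus follow from Lemma~\ref{lem-K} and the next step, applied to $\ell=\ell_0$.

\step{5} Let $\ell$ be a barrier with $\Sigma\cap\{\ell>0\}\ne\emptyset$. Assume that there are $\kappa>0$ and a neighbourhood of $\{0\le\ell\le1\}$ on which $(R_\delta F)$ is $\kappa$-regular for every smooth $F$. We prove that
\begin{equation}\label{flux-limit}
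\Phi_\ell(RF)=\lim_{\delta\to0}\delta\re\la LR_\delta F,\Op(\chi(\ell)^2)R_\delta F\ra\ge0,
\end{equation}
and that $\{f\in L^2(O):\Phi_\ell(RF_f)=0\}$ is a closed subspace of infinite codimension.

For $A=\Op(\chi(\ell)^2)$ and $w=R_\delta F$, the equation gives
\[
\delta\re\la Lw,Aw\ra=\tfrac12\la i[Q,A]w,w\ra-\im\la F',Aw\ra .
\]
The assumption lets us pass to the limit. The sign in \eqref{flux-limit} follows from the sharp G\r{a}rding inequality and \eqref{crude}.

By the Banach--Steinhaus theorem there is $m\ge1$ such that $\|F\|_m$ controls, uniformly in $\delta$, both $\|R_\delta F\|_{-1}$ and the microlocal $L^2$ norm of $R_\delta F$ near $\{0\le\ell\le1\}$. In view of \eqref{global}, $RF=\lim R_\delta F$ exists in every $H^{-\sigma}$ for all $F\in H^m$. Thus $F\mapsto\Phi_\ell(RF)$ is a continuous nonnegative Hermitian form on $H^m$.

This form vanishes on $QC^\infty$, since $RQv-v$ is smooth for smooth $v$ by \eqref{outgoing}. By \eqref{green} and Lemma~\ref{lem-uc}, no nonzero distribution annihilates the space $\{F_f:f\in L^2(O)\}+QC^\infty$. This space is therefore dense in $H^m$, and it suffices to show that the form has infinite rank on $H^m$.

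Since $K$ has zero area, we can choose points $z_1',z_2',\dots$ of $(\Sigma\cap\{\ell>0\})\setminus K$ on distinct orbits. The backward orbit of $z_j'$ crosses $\{k=0\}$ at one point $z_j$, and $\ell(z_j)<0$. The orbit arc $I_j$ from $z_j$ to $z_j'$ is embedded in $S^*\Gamma$. For any such arc there is $v_j\in H^{m+1}$ with $\WF(v_j)=I_j$ and $\WF(Qv_j)=\{z_j,z_j'\}$ \cite[Theorem 26.1.5]{Ho}. Cutting off $Qv_j$ microlocally, we get $F_j\in H^m$ with
\[
\WF(F_j)\subset\{z_j\},\qquad\WF(Qv_j-F_j)\subset\{z_j'\}.
\]
Let $F=\sum c_jF_j$ be a finite sum with some $c_j\ne0$, and let $w=RF$. By Step 2, $w-c_jv_j$ is smooth on the orbit of $z_j$ before $z_j$. Also, $Q(w-c_jv_j)$ is smooth on this orbit before $z_j'$. By propagation of singularities \cite[Theorem 26.1.1]{Ho}, $w-c_jv_j$ is smooth on $I_j\setminus\{z_j'\}$. Hence $w$ is singular at points of $\{\ell>0\}$, while $Qw$ is smooth on that set. Lemma~\ref{lem-flux} gives $\Phi_\ell(w)\ne0$. So the rank is infinite, and Theorem~\ref{thm1} is proved. \proofend

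\section{Proof of Theorem~\ref{thm2}}\label{sect-thm2}

\noindent\underline{Step 1:} We identify the set $K$.

We use the following result \cite[Theorem 6.1]{CdV}, which in contact geometry goes back to Giroux \cite{Gi}. If a real symbol $p$ of degree $0$ on a closed surface has $dp\ne0$ on $\{p=0\}$, and the induced flow on $\Sigma$ is Morse--Smale, then there is $k$ of degree $1$ with $H_pk>0$ on $\{p=0\}$. Since $H_q=rH_p$ on that set, $\Gamma$ is nontrapping.

Each zero or closed orbit lies in $\{k>0\}$ or in $\{k<0\}$, and $K$ is the union of the unstable manifolds of those in $\{k>0\}$. As $K$ has zero area, no repeller lies in $\{k>0\}$. By time reversal, no attractor lies in $\{k<0\}$. Thus $K$ consists of the set $K_0$ of all sinks and attracting closed orbits, together with some saddles and their unstable separatrices. These separatrices tend to $K_0$. The antipodal map exchanges attractors and repellers, so $\pi(K_0)=\cA$. This gives the description of $S$.

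\step{2} Let $F$ be smooth and $w=R_\delta F$; we omit the index $\delta$. We prove that $w$ is $\kappa$-regular near each saddle $z_0\in K$, for some $\kappa>0$ independent of $F$.

Near $z_0$ the set $K$ coincides with the local unstable curve $W$. The canonical one-form vanishes on $H_q$ in $\{q=0\}$, so the cone over $W$ is Lagrangian. Write this cone as $\{q=\theta=0\}$, where $\theta$ is real of degree $1$ and $dq$, $d\theta$ are independent. Then $H_q$ and $H_\theta$ span its tangent spaces, and $H_q$ is radial at $z_0$. Hence there is a real function $y$ of degree $0$ with
\[
y(z_0)=0,\qquad H_\theta y(z_0)=1,\qquad H_qy=\mu y+O(y^2)\ \mbox{ on }W,
\]
where $\mu>0$ is the unstable eigenvalue. Since $H_q\theta$ vanishes on the cone, we can write
\[
H_q\theta=-\alpha\theta+\alpha'q\quad\mbox{near }z_0,
\]
with real $\alpha,\alpha'$ of degree $0$. On the cone, $[H_q,H_\theta]=-\alpha H_\theta+\alpha'H_q$. Applying this to $y$ at $z_0$ gives $\alpha(z_0)=\mu$. The number $\beta=(H_qr/r)(z_0)=(H_qk/k)(z_0)$ is positive. We fix $0<\kappa\le1/4$ such that $\kappa\beta\le\mu/16$ at every saddle in $K$.

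Extend these symbols to $T^*\Gamma\setminus0$, and put $\Theta=\Op(\theta)$, $Y=\Op(y)$, $v=\Theta w$, and
\[
T^{(1)}=Q-\tfrac\mu2Y\Theta,\qquad T^{(2)}=Q-i\Op(\alpha).
\]
Near $z_0$ we have $T^{(2)}\Theta=(\Theta-i\Op(\alpha'))Q$ modulo $\Psi^0$. Therefore, microlocally near $z_0$,
\begin{align}
T^{(1)}_\delta w&=F'-\tfrac\mu2Yv,\label{sys1}\\
T^{(2)}_\delta v&=(\Theta-i\Op(\alpha'))F'+J_0w+\delta J_2w,\label{sys2}
\end{align}
with fixed $J_0\in\Psi^0$ and $J_2\in\Psi^2$. In the notation of Lemma~\ref{lem-comm}, the first operator has $t=q-\frac\mu2y\theta$ and $\gamma=\frac\mu4H_\theta y$. The second has $t=q$ and $\gamma=\alpha$. In both cases
\[
\gamma(z_0)\ge\mu/4,\qquad (H_tr/r)(z_0)=\beta,\qquad yH_ty>0\ \mbox{ on }W\setminus\{z_0\}\mbox{ near }z_0 .
\]

For small $y_0>0$ and $-1\le s\le\kappa$, let $b=r^s\chi_0(y/y_0)\chi_1$ and $B=\Op(b)$. Here $\chi_0\in C_c^\infty(-1,1)$ is even, equals $1$ near $0$, and is nonincreasing on $[0,1)$. The function $\chi_1$ has degree $0$, equals $1$ near $W\cap\{|y|\le y_0\}$, and is supported within distance $O(y_0)$ of $z_0$. For both operators,
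\[
\gamma b^2-bH_tb\ge\tfrac\mu8b^2\quad\mbox{in a neighbourhood of }K .
\]
Outside $K$, both $w$ and $v$ are $\infty$-regular. So we can use \eqref{basic} with $e=0$ and $c=\mu/8$.

Assume that $v$ is $(s-\frac12)$-regular near $\supp b$. Apply \eqref{basic} to \eqref{sys2} and commute $B$ with $J_0$ and $J_2$. The quantities $\|[B,J_0]w\|$ and $\delta^{1/2}\|[B,J_2]w\|_{-1}$ are bounded by \eqref{global}. We obtain
\begin{equation}\label{est-v}
\|Bv\|_{0,\delta}\le C_1\|Bw\|_{0,\delta}+C .
\end{equation}
The constant $C_1$ depends only on $\mu$ and the norms of $J_0$ and $J_2$, and not on $y_0$. Now $w$ is $(-\frac14)$-regular and $v$ is $(-\frac54)$-regular everywhere. Use \eqref{est-v} with $s=-\frac34$, and then with $s=-\frac14$ and a smaller $y_0$. It follows that $v$ is $(-\frac14)$-regular near $z_0$. Hence \eqref{est-v} holds with $s=\kappa$ for all small $y_0$.

Keep $s=\kappa$. Since $|y|\le y_0$ on $\supp b$, the sharp G\r{a}rding inequality gives $\|BYv\|\le2y_0\|Bv\|+C$. Applying \eqref{basic} to \eqref{sys1}, we find
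\begin{equation}\label{est-w}
\|Bw\|_{0,\delta}\le C_2y_0\|Bv\|+C,
\end{equation}
where $C_2$ depends only on $\mu$. All these norms are finite, because $w$ is smooth for $\delta>0$. Choose $y_0$ with $C_1C_2y_0<1$. Then \eqref{est-v} and \eqref{est-w} bound $\|Bw\|_{0,\delta}$, as claimed.

\step{3} We prove that $w$ is $\kappa$-regular on $S^*\Gamma\setminus K_0$.

Only the separatrices in $K$ remain. Consider a compact arc of one of them that starts in the region treated in Step 2. Take a flow box around it in $S^*\Gamma$, with a coordinate $\tau$ such that $X\tau=1$. Put $b=r^\kappa\exp(-M\tau)\chi_2(\tau)\chi_3$. Here $\chi_3$ is a transverse cutoff with $X\chi_3=0$, and $\chi_2\ge0$ is a cutoff, positive on the arc, that increases only in the region already treated. Outside a compact part of that region, $-bH_qb\ge b^2$ if $M$ is large. The claim follows from \eqref{basic}.

\step{4} Proof of \eqref{heat1} and \eqref{heat2}.

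In Case 3 of Theorem~\ref{thm1}, \eqref{heat2} is clear. So let $E(f)<+\infty$ and $w=w_\delta=R_\delta F_f$. For real $\zeta\in C^\infty(\mR^3)$, Green's formula gives
\[
\int_\Omega\zeta|\nabla u_\delta|^2=\re\la\Lambda_i\phi_\delta,\zeta\phi_\delta\ra-\re\int_\Omega\overline{u_\delta}\,\nabla\zeta\cdot\nabla u_\delta .
\]
We have $\|u_\delta\|_{H^j(\Omega)}\le C\|w\|_j$ for $j=0,1$. Commuting $\zeta$ with $D^{1/2}$ and using \eqref{crude}, we get
\begin{equation}\label{volume}
\delta\int_\Omega\zeta|\nabla u_\delta|^2=\delta\re\la Lw,\zeta w\ra+O(\delta^{1/4}).
\end{equation}
If $\tilde\zeta\in C^\infty(\Gamma)$ vanishes near $\cA$, then Step 3 and interpolation give
\[
\delta\|\tilde\zeta w\|_1^2\le\delta\|\tilde\zeta w\|_{1+\kappa}^{2-2\kappa}\|\tilde\zeta w\|_\kappa^{2\kappa}\le C\delta^\kappa .
\]
With \eqref{volume}, this proves \eqref{heat1}.

Let $\mathcal C=\pi(K_1)$, where $K_1$ is a sink or an attracting closed orbit. A local Lyapunov function for $K_1$ yields a barrier $\ell$ with $K_1\subset\{\ell>1\}$, such that $\{\ell\ge0\}$ is an arbitrarily small neighbourhood of $K_1$. By Step 3, such a barrier satisfies the assumption of Step 5 in Section~\ref{sect-thm1}. By the same interpolation as above, the limit in \eqref{flux-limit} is the same for all these barriers.

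Given $U$, choose $0\le\zeta\le1$, supported in $U$ and equal to $1$ near $\mathcal C$. Then choose $\ell$ such that $\chi(\ell)^2\le\zeta\circ\pi$. By \eqref{volume}, \eqref{crude}, and the sharp G\r{a}rding inequality, the left side of \eqref{heat2} is at least $\Phi_\ell(RF_f)$. By Step 5 of Section~\ref{sect-thm1}, this number is positive outside a closed subspace of infinite codimension. \proofend

\section{Proof of Theorem~\ref{thm3}}\label{sect-thm3}

\subsection{Preliminaries}

We regard $\Gamma$ as an embedding of a fixed closed manifold. The space of embeddings is a Baire space. Write $\Gamma$ locally as a graph $x_3=Z(x_1,x_2)$, and describe a tangent direction by $(1,\lambda)$. Then $\Sigma$ is the zero set of $G=Z_{11}+2\lambda Z_{12}+\lambda^2Z_{22}$. On $\Sigma$, the field $X$ is a nonvanishing multiple of
\begin{equation}\label{lie}
G_\lambda(\partial_1+\lambda\partial_2)-(G_1+\lambda G_2)\partial_\lambda .
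\end{equation}
Call $\Gamma$ \emph{nondegenerate} if the following conditions hold:
\begin{enumerate}
\item[(i)] the map $(G,G_\lambda,G_1+\lambda G_2)$ has an invertible differential at each of its zeros, and $G_2\ne0$ there;
\item[(ii)] there is no point at which $II=0$;
\item[(iii)] the derivatives of $Z$ of orders $2,3,4,5$ in one direction never vanish together.
\end{enumerate}
These conditions are open, and they are dense by Thom's transversality theorem. By (i), $\Sigma$ is a smooth surface, and at a zero the linearization of \eqref{lie} on $\Sigma$ is invertible with trace $-G_2\ne0$. So the zeros are hyperbolic. By (iii), $\Gamma$ contains no straight segment. An orbit arc over the parabolic set has $G_\lambda=0$, so it lies in one fibre, and by (ii) it is a point. Thus every nonstationary orbit passes over points of negative curvature.

From now on all surfaces are nondegenerate, and we identify the surfaces $\Sigma$ of nearby embeddings. We orient $\Sigma$ as the boundary of $\{p<0\}$. Each nonstationary orbit then has a left and a right side. No orbit is its own antipodal image, since a time reversing involution of an orbit has a fixed point.

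\medskip
A \emph{square} is a piece of $\Gamma$ of negative curvature that is a graph as above and has a parametrization $\bx(u,v)$, $(u,v)\in[-1,1]^2$, whose coordinate lines are asymptotic. Over a square lie four flow boxes of $X$, two for each family of lines. With $\mathbf e$ the vertical unit vector, we have
\[
\bx_{uu}=a\bx_u+b\bx_v,\qquad \bx_{uv}=\tilde a\bx_u+\tilde b\bx_v+m\mathbf e,\qquad \bx_{vv}=c\bx_u+d\bx_v,
\]
and we may assume $m>0$. As there are no straight segments, $b$ does not vanish identically on any line $v={\rm const}$, nor does $c$ on any line $u={\rm const}$.

Replace $Z$ by $Z+t\psi$, with $\psi$ smooth, real, and supported in the square. In the coordinates $(u,v)$, the Euclidean Hessian of $Z$ is $2m\,du\,dv$. The Hessian of $\psi$ has the diagonal entries
\[
\mathcal L_1\psi=\psi_{uu}-a\psi_u-b\psi_v,\qquad\mathcal L_2\psi=\psi_{vv}-c\psi_u-d\psi_v .
\]
The two families of asymptotic curves therefore become
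\begin{equation}\label{slopes}
\frac{dv}{du}=-\frac{t\mathcal L_1\psi}{2m}+O(t^2|\nabla^2\psi|^2),\qquad\frac{du}{dv}=-\frac{t\mathcal L_2\psi}{2m}+O(t^2|\nabla^2\psi|^2).
\end{equation}
To first order, they are displaced across the square by $-\frac t2M_1\psi$ and $-\frac t2M_2\psi$, where
\[
M_1\psi(v)=\int_{-1}^1\frac{\mathcal L_1\psi}m\,du,\qquad M_2\psi(u)=\int_{-1}^1\frac{\mathcal L_2\psi}m\,dv .
\]

\emph{If $M_1\psi$ and $M_2\psi$ are positive, the orbits in all four boxes move to the same side in $\Sigma$.} Indeed, for $t>0$ the first family moves to the right in the $(u,v)$ plane, whichever way it is traversed, and the second moves to the left. But the derivative of $p$ along the fibre has opposite signs for the two families, so their boxes project to the square with opposite orientations.

Suppose we are given a nonstationary orbit and finitely many orbit arcs, each of which is compact or tends to zeros of $X$ at its open ends. The two families cross transversally. So we can choose a point $z$ of the orbit and a small square centred at $\pi(z)$, such that the arcs meet the four boxes only along the central lines through $z$ and $-z$. We call such a square \emph{adapted} to the arcs. Let $z$ belong to the first family, and take $\psi=v\psi_0(u)$ near $v=0$. Then $M_1\psi(0)=-\int(b\psi_0/m)\,du$, which can have either sign. Hence we can move the central lines through $\pm z$, at nonzero speed, both to the left or both to the right. We call this perturbation a \emph{push}.

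\medskip
A push gives no control over the other orbits in the boxes. To gain such control we compute the adjoints of $M_1$ and $M_2$. Equating mixed third derivatives of $\bx$ gives
\[
m_u=(a-\tilde b)m,\qquad m_v=(d-\tilde a)m,\qquad\tilde b_u=b_v+\tilde b(a-\tilde b)+b(d-\tilde a).
\]
Hence $(1/m)_u+a/m=\tilde b/m$ and $(\tilde b/m)_u+(b/m)_v=2b_v/m$. Integration by parts yields
\begin{equation}\label{M1}
M_1\psi=\int_{-1}^1\frac{2b_v}m\psi\,du-\frac d{dv}\int_{-1}^1\frac bm\psi\,du,
\end{equation}
and a symmetric formula for $M_2\psi$. So a pair $\mu_1(v)$, $\mu_2(u)$ annihilates $(M_1\psi,M_2\psi)$ for all $\psi$ supported in the open square if and only if
\begin{equation}\label{adjoint}
2b_v\mu_1+b\mu_1'+2c_u\mu_2+c\mu_2'=0 .
\end{equation}
With $\mu_1,\mu_2$ nowhere zero, this is the classical equation of the $R$-surfaces of projective differential geometry. We call $\Gamma$ \emph{twistable} if \eqref{adjoint} has no nonzero smooth solution in the interior of any square.

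\begin{lemma}\label{lem-jets}
Let $Y\subset\Gamma$ be closed and nowhere dense. Arbitrarily close to $\Gamma$ there are twistable surfaces that agree with $\Gamma$ to infinite order along $Y$.
\end{lemma}

\noindent{\bf Proof.} Call the $8$-jet of a surface at a point of negative curvature exceptional if, for some surface with this jet, \eqref{adjoint} has a smooth local solution that does not vanish at the point. We claim that the exceptional jets form a meagre set.

A change of parameters $u=u(\hat u)$, $v=v(\hat v)$ preserves \eqref{adjoint} if $\mu_1,\mu_2$ are replaced by $v'^2\mu_1,u'^2\mu_2$. So we may assume that $u$ and $v$ vanish at the point and are arc lengths on the two asymptotic curves through it. Up to finitely many choices, the $j$-jet of $\bx$ is then a smooth function of the $(j+1)$-jet of $Z$. Let $x$ be the horizontal part of $\bx$. Differentiating $Z''(x_u,x_u)=0$ and $Z''(x_v,x_v)=0$ gives
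\[
b=-\frac{Z'''(x_u,x_u,x_u)}{2m},\qquad c=-\frac{Z'''(x_v,x_v,x_v)}{2m}.
\]
Let $D_1,D_2$ be the derivatives in the constant directions $x_u(0),x_v(0)$. The derivative $\partial_u^i\partial_v^j$ of the left side of \eqref{adjoint} at the point equals
\[
-m^{-1}D_1^iD_2^j\big(\mu_1(0)D_1^3D_2+\mu_2(0)D_1D_2^3\big)Z
\]
plus a smooth function of the $(i+j+3)$-jet of $Z$ and the $(i+j+1)$-jets of $\mu_1,\mu_2$. If $(\mu_1(0),\mu_2(0))\ne0$, the displayed linear forms with a given value of $i+j$ are independent. So the $15$ equations with $i+j\le4$ define a submanifold of codimension $15$ in the space of $8$-jets of $Z$ and $5$-jets of $(\mu_1,\mu_2)$. The latter jets depend on $12$ parameters. The projection of the submanifold to the $8$-jets of $Z$ is therefore a countable union of compact null sets. This proves the claim.

Choose a sequence in $\Gamma\setminus Y$ that is dense in $\Gamma$. The perturbations that vanish to infinite order on $Y$ form a Fr\'echet space. Near $0$ in this space, the $8$-jet at each chosen point is a continuous open map. By Baire's theorem there are arbitrarily small perturbations for which none of these jets is exceptional. A smooth solution of \eqref{adjoint} then vanishes on a dense set. \proofend

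\begin{lemma}\label{lem-twist}
Let $\Gamma$ be twistable. For each square there is a smooth family $\Gamma_t$, $|t|\le t_0$, with $\Gamma_0=\Gamma$ and $\Gamma_t=\Gamma$ outside the square, that has the following property. In each of the four boxes, the exit point of the orbit with a given entry point moves weakly to the left as $t$ increases. Its speed has a positive lower bound when the entry point stays in a compact part of the open entry side.
\end{lemma}

\noindent{\bf Proof.} Let $\zeta(s)=\exp(-1/(1-s^2))$. Consider $\psi=\zeta(u)\zeta(v)\varphi$ with real $\varphi\in C^\infty([-1,1]^2)$, extended by zero. By \eqref{M1},
\[
M_1\psi=\frac{\zeta(v)}{(1-v^2)^2}\,\widetilde M_1\varphi,\qquad\widetilde M_1\varphi(\pm1)=\pm2\int_{-1}^1\zeta(u)\,\frac{b\varphi}m(u,\pm1)\,du,
\]
where $\widetilde M_1\varphi$ is smooth on $[-1,1]$. Define $\widetilde M_2$ in the same way.

We claim that the pairs $(\widetilde M_1\varphi,\widetilde M_2\varphi)$ are dense in $C([-1,1])^2$. Let a pair of measures annihilate them. Multiplying by $\zeta(s)(1-s^2)^{-2}$, we get a distributional solution $(\mu_1,\mu_2)$ of \eqref{adjoint} in the open square. Given $v_0$, integrate \eqref{adjoint} against a test function of $u$ that is not orthogonal to $b(\cdot,v_0)$. Near $v_0$ this gives a nonsingular linear differential equation for $\mu_1$, with smooth coefficients and a smooth right side. So $\mu_1$ is smooth, and likewise $\mu_2$. Since $\Gamma$ is twistable, both vanish. The measures are thus carried by the end points. To see that each of the four masses is zero, take $\varphi$ supported near an interior point of the corresponding side at which $b\ne0$, respectively $c\ne0$. The claim follows from the Hahn--Banach theorem.

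Fix $\varphi$ with $\widetilde M_1\varphi\ge1$ and $\widetilde M_2\varphi\ge1$. Then $M_1\psi\ge\zeta$ and $M_2\psi\ge\zeta$. It remains to control the nonlinear terms near the sides of the square. Put $\omega=\zeta^{3/4}$. This function is Lipschitz, and the derivatives of $\psi$ up to order three are $O(\omega(v))$. The slope $\Xi(t,u,v)$ of the first family is a smooth function of the entries of $t\nabla^2\psi/m$, with the linear part given in \eqref{slopes}. Hence
\[
|\Xi|+|\Xi_v|\le C|t|\omega(v),\qquad \Xi_t=-\frac{\mathcal L_1\psi}{2m}+O(|t|\omega(v)^2).
\]
By Gronwall's lemma, the solution with $v(-1)=v_0$ satisfies $|v(u)-v_0|\le C|t|\omega(v_0)$. Thus $\omega\le C\omega(v_0)$ between $v_0$ and $v(u)$. The variational equation now gives
\[
\partial_tv(1)=-\tfrac12M_1\psi(v_0)+O(|t|\zeta(v_0)^{3/2})\le-\tfrac14\zeta(v_0)
\]
for small $|t|$. The second family is treated in the same way. So all orbits move to one side, which is the left after replacing $\psi$ by $-\psi$ if necessary. \proofend

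\subsection{Proof of Theorem~\ref{thm3}}

\noindent\underline{Step 1:} We remove the saddle connections.

Call a point of $\Sigma$, or its orbit, \emph{captured} if the forward orbit tends to a sink, or meets the interior of a compact transversal segment that a continuous return map sends into its own interior. This is an open condition on the pair formed by the surface and the point. The $\omega$-limit set of a captured orbit is a sink or a closed orbit. A separatrix will mean an unstable separatrix of a saddle unless we say otherwise. We prove that all separatrices are captured for an open and dense set of surfaces.

Any nonempty open set of surfaces contains a nonempty open set $\cU$ on which the separatrices vary continuously and the same ones are captured. To find $\cU$, maximize the number of captured separatrices locally. Call the other separatrices \emph{free}. We must show that there are none.

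A \emph{connection} is a separatrix that ends at a saddle; it is free. The orbits just to its left leave that saddle along a separatrix, which we call its left successor. A \emph{left cycle} is either a closed orbit or a cyclic sequence of connections, each followed by its left successor. On a transversal $(0,y_1]$ to the left of the cycle there is an increasing return map $\Pi$ with $\Pi(0+)=0$. Everything we say about left cycles also holds for right cycles.

\medskip
(a) \emph{Let a surface in $\cU$ have a left cycle with $\Pi(y_1)<y_1$. Then the cycle contains no connection, and no free separatrix meets $(0,y_1)$.}

Push one orbit of the cycle slightly to the left, in a square adapted to the cycle. The new return map is defined on $(0,y_1]$ and satisfies $\Pi(0+)>0$ and $\Pi(y_1)<y_1$. So every point of $(0,y_1)$ is captured. A separatrix that met $(0,y_1)$ still meets it, and a pushed connection now meets it. In either case a free separatrix would become captured, contrary to the choice of $\cU$.

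\medskip
(b) \emph{For a surface in $\cU$, let $\gamma$ be a free separatrix that is not a connection. Then $\gamma$ accumulates on a stable separatrix $\gamma'$ that is not a connection. Moreover, $\gamma$ crosses some closed transversal infinitely often.}

The $\omega$-limit set of $\gamma$ is not a single zero. If it contains no zero, it is a closed orbit. This is Schwartz's theorem \cite{Sc}: for a smooth flow on a closed connected orientable surface, a limit set without zeros is a closed orbit or the whole surface, which is then a torus. If it contains a zero, that zero is a saddle, and $\gamma$ accumulates on one of its stable separatrices, say from the left. If all stable separatrices in the limit set are connections, we can follow their left sides backwards until we obtain a left cycle.

So, if the first assertion fails, $\gamma$ accumulates on a cycle, say from the left. It then meets the transversal at a small $y_1>0$. If $\Pi(y_1)\ge y_1$, the backward orbit of $y_1$ crosses the transversal infinitely often, which is impossible for a separatrix. Thus $\Pi(y_1)<y_1$ and $\gamma$ meets $(0,y_1)$. This contradicts (a).

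The $\alpha$-limit set of $\gamma'$ is not a single saddle. It contains no repelling zero either, since it lies in the $\omega$-limit set of $\gamma$. So it contains a regular point, and $\gamma'$ meets a small transversal at that point twice. Close the arc between two such crossings along the transversal, and tilt it slightly. Since $\Sigma$ is orientable, this gives a closed transversal that crosses $\gamma'$. As $\gamma$ accumulates on $\gamma'$, it crosses this curve infinitely often.

\medskip
Now choose $\Gamma\in\cU$ with the largest possible number of connections. Apply Lemma~\ref{lem-jets} with $Y$ the projection of their closures. This preserves the connections, so we may assume that $\Gamma$ is twistable.

\medskip
(c) \emph{Every free separatrix of this surface is a connection.}

Otherwise take $\gamma$ and $\gamma'$ as in (b). Choose $z\in\gamma'$ and a square centred at $\pi(z)$, adapted to the connections and to the forward orbit of $z$. Let $\Gamma_t\in\cU$, $|t|\le t_0$, be the family from Lemma~\ref{lem-twist}, and let $\gamma_t$ be the continuation of $\gamma$. All connections of $\Gamma$ persist. By maximality, $\gamma_t$ is never a connection.

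On the exit side of the box through $z$, take a coordinate $y$ that increases to the left and vanishes on the orbit arc through $z$. The forward orbit of $y=0$ avoids the boxes and ends at a saddle for every $t$. Hence $\gamma_t$ never passes through $y=0$. On the other hand, $\gamma$ crosses this side at points $y(0)\ne0$ arbitrarily close to $0$. Say $y(0)<0$; otherwise we use negative $t$ below.

Consider the arc of $\gamma$ from a fixed point near its saddle to this crossing. By the implicit function theorem it continues to an arc of $\gamma_t$ that ends at a point $y(t)$, as long as its travel time stays bounded. Locally in $t$, the end point is given by a composition of finitely many transition maps, all of which preserve left and right. Those outside the boxes do not depend on $t$, and those across the boxes move points weakly to the left. The last passage gives $y'(t)\ge c_0>0$ while $y(t)$ is near $0$, with $c_0$ independent of the chosen crossing.

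Take $|y(0)|<c_0t_0$ small. Since $y(t)$ cannot reach $0$, the travel time must tend to infinity as $t$ increases to some $t_1\le t_0$. By (b), $\gamma_{t_1}$ crosses a closed transversal infinitely often. Move this curve slightly along the flow, so that it avoids the initial point of our arcs and the limit of their end points. For $t$ near $t_1$, the intersection number of the arc with the curve is then constant, and all crossings have the same sign. But the number of crossings tends to infinity as $t\to t_1$. This contradiction proves (c).

\medskip
(d) \emph{This surface has no connection.}

Suppose that the left successor of a connection is captured. A small push of the connection to the left makes it captured too, which is impossible in $\cU$. By (c), the left successor of a connection is therefore a connection. So if there is a connection, there is a left cycle of connections. By (a), its return map satisfies $\Pi(y)\ge y$ near $0$. The antipodal image of the cycle has the return map $\Pi^{-1}$, so (a) also gives $\Pi(y)\le y$. Thus all orbits just to the left of the cycle are closed. Push one of them towards the cycle, in a square adapted to both. The cycle persists, and now $\Pi(y_1)<y_1$ at some point. This contradicts (a).

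By (c) and (d) there is no free separatrix, and Step 1 is complete.

\step{2} We prove that, on an open and dense set of surfaces, every component of $\Sigma$ without zeros has a closed orbit.

Start from a twistable surface, and suppose that such a component has no closed orbit. It is a torus. By the theory of Poincar\'e and Denjoy, the flow has a global closed transversal whose return map $\Pi_0$ is minimal. Apply Lemma~\ref{lem-twist} in a square whose boxes avoid this transversal, with one box in the given torus. The lifted return maps satisfy $\Pi_t\ge\Pi_0$ for $t>0$, with strict inequality on an arc. By minimality, $\Pi_t^n>\Pi_0^n$ everywhere for some $n$. An irrational rotation number increases strictly under a strict increase of the map \cite[Section 11.1]{KH}. So the rotation number is rational for some arbitrarily small $t$, and a closed orbit appears.

We make its existence stable. Let $\Pi$ be its return map, with the orbit at $0$. We may assume that $\Pi(y_1)\ne y_1$ for some small $y_1$, after pushing a neighbouring closed orbit if necessary. A smaller push of the original orbit gives $\Pi(0)$ the sign opposite to that of $\Pi(y_1)-y_1$. Then all nearby surfaces have a closed orbit in this component. We treat the finitely many components in turn.

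\step{3} We prove that the Morse--Smale surfaces form an open and dense set.

The Morse--Smale property of a vector field on a closed surface is $C^1$ open \cite[Chapter 4]{PdM}. So only density is at issue. For $T>0$, the closed orbits of period at most $T$ stay away from the hyperbolic zeros and form a compact set. The condition that they are all hyperbolic is therefore open.

It is also dense. By compactness there are finitely many closed orbits, with return maps $\Pi_j$ on small transversals, such that every closed orbit of period at most $T$ of a nearby surface is a fixed point of some $\Pi_j$. For each $j$ take a push with parameter $t_j$, in a square adapted to the $j$th orbit. The transversals can be chosen so small that $\partial_{t_j}\Pi_j\ne0$ on them. Superpose these pushes. By Sard's theorem, for almost all small parameters, $0$ is a regular value of every function $\Pi_j(y)-y$.

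By Baire's theorem, a dense set of surfaces satisfies the conclusions of Steps 1 and 2 and has only hyperbolic closed orbits. Consider such a surface. It has no connection. Suppose that an $\omega$-limit set contains a saddle and another point. Then it contains a separatrix, which is captured. So the orbit itself is captured, and its limit set contains no saddle, a contradiction. By Schwartz's theorem and Step 2, every $\omega$-limit set is thus a zero or a closed orbit. By antipodal symmetry the same holds for $\alpha$-limit sets.

It follows that each regular point lies in the open basin of a hyperbolic attractor or repeller. If there were infinitely many closed orbits, they would accumulate at a regular point, which is therefore impossible. Hence the surface is Morse--Smale.

\step{4} We prove that $\cN=\{0\}$ on an open and dense subset of the nontrapping surfaces.

An escape function for $\Gamma$ is also one for nearby surfaces. The operator $Q$, transported to a fixed manifold, depends continuously on the embedding in the topology of $\Psi^1$. So the constants in \eqref{kernel-est} are locally uniform. Consequently, if $\Gamma_j\to\Gamma$, orthonormal systems in $\cN(\Gamma_j)$ have subsequences that converge in $C^\infty$ to orthonormal systems in $\cN(\Gamma)$. Thus $\dim\cN$ is upper semicontinuous, and the condition $\cN=\{0\}$ is open.

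If it is not dense, then $\dim\cN$ is constant and positive on some open set. Take $\Gamma$ in this set and a real $\psi\in\cN\setminus\{0\}$. For real $V\in C^\infty(\Gamma)$, let $\Gamma_t=\{x+tV(x)\nu(x)\}$, and identify $\Gamma_t$ with $\Gamma$. Since the dimension is constant, there are $\psi_t\in\cN(\Gamma_t)$ with $\psi_t\to\psi$ along a sequence $t\to0$. The bilinear form
\[
\mathcal B_t(\psi_1,\psi_2)=\int_{\Omega_t}\nabla\cH_t\psi_1\cdot\nabla\cH_t\psi_2-\int_{\mR^3\setminus\Omega_t}\nabla\cH_t\psi_1\cdot\nabla\cH_t\psi_2
\]
on $H^{1/2}(\Gamma)$ is smooth in $t$. We have $\mathcal B_t(\psi_t,\psi)=\mathcal B_0(\psi_t,\psi)=0$. Subtract, divide by $t$, and use Hadamard's formula for the two Dirichlet integrals (compare \cite{Gr}). Since $\Lambda_i\psi=\Lambda_e\psi$, we get
\[
0=\frac d{dt}\mathcal B_t(\psi,\psi)\Big|_{t=0}=2\int_\Gamma V\big(|\nabla_\Gamma\psi|^2-|\Lambda_i\psi|^2\big).
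\]
As $V$ is arbitrary, $|\nabla_\Gamma\psi|=|\Lambda_i\psi|$ on $\Gamma$. At a maximum point of $\psi$ the left side vanishes. By Hopf's lemma, $\cH\psi$ is then constant on a component of $\Omega$. This contradicts Lemma~\ref{lem-uc}.

Morse--Smale surfaces are nontrapping, so Steps 3 and 4 prove Theorem~\ref{thm3}. \proofend

\section{An illustration: tori of revolution}\label{sect-torus}

Let $\Gamma$ be obtained by rotating, about a vertical axis, a simple closed curve of curvature $\varkappa>0$ that lies in an open half-plane bounded by the axis. Round tori are the simplest examples. Let $\vartheta$ be the angle from the outward radial direction to $\nu$, let $\varphi$ be the angle of rotation, and let $\varrho(\vartheta)$ be the distance to the axis. The principal curvatures are $\varkappa$ and $\cos\vartheta/\varrho$. With $\lambda=\sqrt{\varkappa\varrho}$ we find
\[
-r^2p=\varkappa\varrho^{-2}\big(\xi_\varphi^2+\lambda^2\cos\vartheta\,\xi_\vartheta^2\big).
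\]
Near $\Sigma$, $p$ is thus a negative multiple of $\tilde p=\lambda^2\cos\vartheta+\xi_\varphi^2/\xi_\vartheta^2$. On $\Sigma$,
\[
H_{\tilde p}(\lambda\sin\vartheta\,\xi_\vartheta)=2\lambda^2\cos\vartheta\,(\lambda\sin\vartheta)'-(\lambda^2\cos\vartheta)'\lambda\sin\vartheta=\lambda^3(1+\cos^2\vartheta)>0 .
\]
So $k=-\lambda\sin\vartheta\,\xi_\vartheta$ is an escape function, and Theorem~\ref{thm1} applies.

The momentum $\xi_\varphi$ is conserved. On an orbit in $\{q=0\}$ with $\xi_\varphi\ne0$, the function $r$ is bounded below, so $k\to-\infty$ in negative time. Therefore $K\subset\Sigma\cap\{\xi_\varphi=0\}$, and $S$ lies in the two circles $\cos\vartheta=0$.

The sources in a given ball that do not excite $\cN$ form a subspace of finite codimension. For all of them, the field converges away from the top and bottom circles of the torus. Outside a further subspace of infinite codimension, the power tends to a positive limit, and in that limit all the heat is produced on these two circles.

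\begin{thebibliography}{99}

\bibitem{ACKLM} H. Ammari, G. Ciraolo, H. Kang, H. Lee, and G. W. Milton, \emph{Spectral theory of a Neumann--Poincar\'e-type operator and analysis of cloaking due to anomalous localized resonance}, Arch. Ration. Mech. Anal. 208 (2013).

\bibitem{AKMN} K. Ando, H. Kang, Y. Miyanishi, and T. Nakazawa, \emph{Surface localization of plasmons in three dimensions and convexity}, SIAM J. Appl. Math. 81 (2021); arXiv:2007.16157.

\bibitem{CPP} C. Cacciapuoti, K. Pankrashkin, and A. Posilicano, \emph{Self-adjoint indefinite Laplacians}, J. Anal. Math. 139 (2019).

\bibitem{CdV} Y. Colin de Verdi\`ere, \emph{Spectral theory of pseudodifferential operators of degree 0 and an application to forced linear waves}, Anal. PDE 13 (2020); arXiv:1804.03367.

\bibitem{CSR} Y. Colin de Verdi\`ere and L. Saint-Raymond, \emph{Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0}, Comm. Pure Appl. Math. 73 (2020).

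\bibitem{DZ15} S. Dyatlov and M. Zworski, \emph{Stochastic stability of Pollicott--Ruelle resonances}, Nonlinearity 28 (2015).

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Microlocal analysis of forced waves}, Pure Appl. Anal. 1 (2019).

\bibitem{FW} N. Frantz and M. Wrochna, \emph{Long-time evolution of forced waves in the low viscosity regime}, arXiv:2508.00189.

\bibitem{GZ} J. Galkowski and M. Zworski, \emph{Viscosity limits for zeroth-order pseudodifferential operators}, Comm. Pure Appl. Math. 75 (2022).

\bibitem{GGS} R. Garcia, C. Gutierrez, and J. Sotomayor, \emph{Structural stability of asymptotic lines on surfaces immersed in $\mR^3$}, Bull. Sci. Math. 123 (1999).

\bibitem{Gi} E. Giroux, \emph{Convexit\'e en topologie de contact}, Comment. Math. Helv. 66 (1991).

\bibitem{GHS} M. Goffeng, J. Helsing, and M. Sundqvist, \emph{Finding geometric criteria for negative eigenvalues of the Neumann--Poincar\'e operator}, arXiv:2611.09739.

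\bibitem{Gr} D. Grieser, \emph{The plasmonic eigenvalue problem}, Rev. Math. Phys. 26 (2014).

\bibitem{HMV} A. Hassell, R. Melrose, and A. Vasy, \emph{Spectral and scattering theory for symbolic potentials of order zero}, Adv. Math. 181 (2004).

\bibitem{HS} I. Herbst and E. Skibsted, \emph{Absence of quantum states corresponding to unstable classical channels}, Ann. Henri Poincar\'e 9 (2008).

\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III, IV}, Springer, 1985.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.

\bibitem{KLO} H. Kettunen, M. Lassas, and P. Ola, \emph{On absence and existence of the anomalous localized resonance without the quasi-static approximation}, SIAM J. Appl. Math. 78 (2018); arXiv:1406.6224.

\bibitem{KLSW} R. V. Kohn, J. Lu, B. Schweizer, and M. I. Weinstein, \emph{A variational perspective on cloaking by anomalous localized resonance}, Comm. Math. Phys. 328 (2014).

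\bibitem{Me} R. Melrose, \emph{Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces}, in Spectral and Scattering Theory, Dekker, 1994.

\bibitem{MN} G. W. Milton and N.-A. Nicorovici, \emph{On the cloaking effects associated with anomalous localized resonance}, Proc. R. Soc. A 462 (2006).

\bibitem{Ng15} H.-M. Nguyen, \emph{Cloaking via anomalous localized resonance for doubly complementary media in the quasistatic regime}, J. Eur. Math. Soc. 17 (2015).

\bibitem{Ng16} H.-M. Nguyen, \emph{Limiting absorption principle and well-posedness for the Helmholtz equation with sign changing coefficients}, J. Math. Pures Appl. 106 (2016).

\bibitem{NN} H.-M. Nguyen and L. H. Nguyen, \emph{Localized and complete resonance in plasmonic structures}, ESAIM Math. Model. Numer. Anal. 49 (2015); arXiv:1310.3633.

\bibitem{NMM} N.-A. Nicorovici, R. C. McPhedran, and G. W. Milton, \emph{Optical and dielectric properties of partially resonant composites}, Phys. Rev. B 49 (1994).

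\bibitem{Ola} P. Ola, \emph{Remarks on a transmission problem}, J. Math. Anal. Appl. 196 (1995).

\bibitem{PdM} J. Palis and W. de Melo, \emph{Geometric Theory of Dynamical Systems}, Springer, 1982.

\bibitem{Pe} M. M. Peixoto, \emph{Structural stability on two-dimensional manifolds}, Topology 1 (1962).

\bibitem{Sc} A. J. Schwartz, \emph{A generalization of a Poincar\'e--Bendixson theorem to closed two-dimensional manifolds}, Amer. J. Math. 85 (1963).

\bibitem{Ta} M. E. Taylor, \emph{Partial Differential Equations II}, Springer, 1996.

\bibitem{Va} A. Vasy, \emph{Microlocal analysis of asymptotically hyperbolic and Kerr--de Sitter spaces}, Invent. Math. 194 (2013).

\bibitem{Ve} V. G. Veselago, \emph{The electrodynamics of substances with simultaneously negative values of $\eps$ and $\mu$}, Sov. Phys. Usp. 10 (1968).

\end{thebibliography}

\end{document}
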